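\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}

\def\PNP{P${}={}$NP}
\let\oldendproof\endproof
\def\endproof{\qed\oldendproof}

\begin{document}

\title{A Nearly Optimal Approximation for Directed Longest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm that approximates the longest path in an arbitrary $n$-vertex directed graph within a factor of $O(n\log\log n/\log^2 n)$. The best ratio previously known, $O(n/\log n)$, came from color coding in 1995. The new ratio is nearly the best possible: by a construction of Bj\"orklund, Husfeldt, and Khanna, a ratio of $n/\log^{2+\epsilon}n$ would allow 3SAT formulas with $m$ clauses to be decided in time $2^{O(m^{1-\delta})}$ for some $\delta>0$. If no such algorithm for 3SAT exists, the optimal ratio is therefore $n/\log^{2\pm o(1)}n$, and we determine the optimal ratio for each quasi-polynomial running time to the same precision. We also show that, unless \PNP, the exponents in Eppstein's paired approximation of long paths and large acyclic induced subgraphs cannot both be lowered.
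\end{abstract}

\section{Introduction}

For the hardest optimization problems, a lower bound of $n^{1-\epsilon}$ on the approximation ratio leaves a question behind. A ratio of $n$ is trivial to achieve, so by how much can an efficient algorithm beat it? For the longest path in a directed graph, two bounds have long enclosed the answer. Color coding~\cite{AYZ} saves a factor of $\log n$, and a reduction of Bj\"orklund, Husfeldt, and Khanna~\cite{BHK} indicates that no polynomial-time algorithm can save much more than $\log^2 n$. We show that the second exponent is the correct one, by giving an algorithm that saves a factor of $\log^2 n/\log\log n$ on every directed graph.

Our starting point is Eppstein's study of paired approximation problems~\cite{Epp}, which records this gap. His algorithms exploit the shape of a depth-first search forest. A tall forest contains a long path, and a short one yields a good solution to some other problem, such as a large acyclic induced subgraph. We use a short forest to solve the \emph{same} problem. It organizes the graph into a shallow hierarchy of strongly connected subgraphs, and a shallow hierarchy cannot break a long path into many pieces. We descend through this hierarchy in steps. Each step adds $\log n$ vertices to the path under construction and gives up only a polylogarithmic factor in the length of the longest path still available. When the optimal path has polynomial length, there is room for $\Omega(\log n/\log\log n)$ steps.

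Throughout, paths are simple and directed, and the size $|P|$ of a path is its number of vertices. We write $L$ for the size of a longest path in the input graph. Logarithms are binary.

\subsection{New Results}

Our main result is the following.

\medskip\noindent
\textbf{Directed longest path.}
In deterministic polynomial time we find a path of size
\[
\Omega\left(\min\left\{L,\ \frac{\log n\,\log L}{\log\log n}\right\}\right),
\]
which is an $O(n\log\log n/\log^2 n)$-approximation. More generally, for any $k\ge\log n$, time $2^{O(k)}$ suffices to find a path of size $\Omega(\min\{L,k\log L/\log k\})$. Color coding guarantees size $\min\{L,k\}$ in the same time.

\medskip\noindent
The algorithm matches the known hardness construction.

\medskip\noindent
\textbf{The threshold of approximability.}
Assume that there is no $\delta>0$ for which 3SAT formulas with $m$ clauses can be decided in time $2^{O(m^{1-\delta})}$. Then, for every constant $C\ge1$, the best ratio achievable in deterministic time $2^{O(\log^C n)}$ is $n/\log^{C+1\pm o(1)}n$. The lower bound here is that of~\cite{BHK}, with its parameters adjusted; the upper bound is new. We do not determine whether the factor of $\log\log n$ in the upper bound is necessary.

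\medskip\noindent
By placing independent set instances inside the same construction, we also prove a new negative result.

\medskip\noindent
\textbf{Longest path and acyclic induced subgraph.}
For any $0<\epsilon<1$, Eppstein~\cite{Epp} finds in linear time either an $n^\epsilon$-approximate longest path or an $n^{1-\epsilon}$-approximate largest acyclic induced subgraph. We show that lowering both exponents by any positive constant is NP-hard. Thus every point on his tradeoff curve is optimal in this sense.

\subsection{Related Work}

\noindent
\textbf{Directed paths.}
Alon, Yuster, and Zwick~\cite{AYZ} find a path of size $k$, when there is one, in time $2^{O(k)}n^{O(1)}$. We know of no earlier improvement to the resulting $O(n/\log n)$ ratio for general directed graphs. The closest result to ours is an algorithm of Bj\"orklund, Husfeldt, and Khanna~\cite{BHK} that finds a path of size $\Omega(\log^2 n/\log\log n)$ in graphs that are Hamiltonian and have bounded outdegree. Under a degree bound, all paths of logarithmic size leaving a vertex can be listed in polynomial time. Without one there may be $n^{\Theta(\log n)}$ of them, and a wrong choice can cut off the rest of the graph. We get around this by choosing the subgraph in which the path will continue before choosing the route to it.

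\medskip\noindent
\textbf{Undirected paths.}
The plan of concatenating logarithmically long paths through nested subgraphs goes back to work on undirected graphs by Vishwanathan~\cite{Vis} and by Bj\"orklund and Husfeldt~\cite{BH}. Gabow~\cite{Gab} later found undirected paths of superpolylogarithmic size. Our results do not improve the bounds for undirected graphs.

\medskip\noindent
\textbf{Tools.}
Our hierarchy is the loop nesting forest familiar from flow graph analysis~\cite{Tar,Hav}. Our one exponential-time subroutine beyond color coding is the algorithm of Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi~\cite{FLPSZ} for finding a path of at least a given size between two given vertices. We reproduce its short proof below.

\medskip\noindent
\textbf{Lower bounds.}
Unless \PNP, directed longest paths cannot be approximated within $n^{1-\epsilon}$~\cite{BHK}. The finer lower bound in that paper assumes that satisfiability has no subexponential algorithm. In view of the recently announced subexponential algorithms for NP-complete problems (see~\cite{ELSX}), we use only the weaker assumption stated above. Both lower bounds rest on the NP-hardness of the two disjoint paths problem, due to Fortune, Hopcroft, and Wyllie~\cite{FHW}.

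\section{Cells of the depth-first search forest}

Fix a depth-first search of a directed graph $G$. We define a family of vertex sets, called \emph{cells}, recursively. The strongly connected components of $G$ are the cells of depth one. The \emph{root} $r(S)$ of a cell $S$ is the vertex of $S$ that the search reaches first. The \emph{children} of $S$ are the strongly connected components of $G[S\setminus\{r(S)\}]$; they are cells, with depth one greater than that of $S$. Any two cells are nested or disjoint. Every vertex is the root of exactly one cell, so there are $n$ cells, and they can be constructed in polynomial time.

Let $h$ be the smallest integer with the following three properties:
\begin{enumerate}
\item[(a)] Every cell has depth at most $h$.
\item[(b)] For every cell $S$ and all $u,v\in S$, the graph $G[S]$ has a path from $u$ to $v$ of size at most $h$.
\item[(c)] In $G$, and in each graph $G[S\setminus\{r(S)\}]$, every path meets at most $h$ strongly connected components.
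\end{enumerate}
When $h$ is large, a long path is easy to find.

\begin{lemma}\label{lem:easy}
A path of size at least $h$ can be found in polynomial time.
\end{lemma}

\begin{proof}
For each of the three properties, we find a path whose size is at least the smallest value satisfying that property, and we return the longest of the three paths.

When the search reaches $r(S)$, all other vertices of $S$ are unvisited and are reachable from $r(S)$ within $S$. They therefore become descendants of $r(S)$ in the search forest. Hence the roots of a chain of nested cells lie on one root-to-leaf path of the forest, and a longest such path serves for~(a).

For (b), compute shortest paths between all pairs of vertices in each cell.

For (c), contract the strongly connected components of each graph in question and compute a longest path in the resulting acyclic graph. This path lifts to a path of $G$ through the same components, because inside each component the vertex of entry can be joined to the vertex of exit.
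\end{proof}

When $h$ is small, long paths are robust in two ways. First, we may prescribe where they start.

\begin{lemma}\label{lem:start}
Let $S$ be a cell and let $P$ be a path in $G[S]$. Then every vertex $v\in S$ is the start of a path in $G[S]$ of size at least $|P|/h$.
\end{lemma}

\begin{proof}
By (b), there is a path $Q$ in $G[S]$ of size at most $h$ from $v$ to the first vertex of $P$. Cut $P$ immediately before each of its vertices that belongs to $Q$. This partitions $P$ into at most $h$ subpaths, each of which meets $Q$ in its first vertex and nowhere else. Follow $Q$ from $v$ to the first vertex of the longest of these subpaths, and then follow that subpath.
\end{proof}

Second, a large part of a long path lies in a single cell that avoids any given small set of vertices. This is the key to the algorithm. There are too many small sets to try them all, but there are only $n$ cells.

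\begin{lemma}\label{lem:avoid}
Let $S$ be a cell, let $Z$ be a nonempty subset of $S$ with $|Z|\le k$, and let $P$ be a path in $G[S]$ with $|P|\ge2kh$. Then some cell $A\subseteq S\setminus Z$ contains a subpath of $P$ of size at least $|P|/(4kh^3)$.
\end{lemma}

\begin{proof}
For each cell $R\subseteq S$, we partition the vertices of $P$ that lie in $R$ into subpaths of $P$, called the \emph{pieces} of $R$. The only piece of $S$ is $P$. Given the pieces of $R$, delete $r(R)$ from them. This increases their number by at most one and leaves a collection of paths in $G[R\setminus\{r(R)\}]$. A path cannot leave a strongly connected component and later return to it, so each of these paths meets each child of $R$ in a single subpath or not at all. These subpaths are the pieces of the children.

A child has at most one more piece than its parent, so by (a) every cell has at most $h$ pieces. After the root of a cell is deleted there are at most $h+1\le2h$ paths, and by (c) each of them meets at most $h$ children. Thus the children of any one cell have at most $2h^2$ pieces in total.

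Call a cell $R\subseteq S$ \emph{marked} if it meets $Z$. The cell $S$ is marked, and by (a) at most $kh$ cells are marked. By descending from $S$ through the cells that contain a given vertex of $P$, we see that this vertex either is the root of a marked cell or lies in an unmarked child of a marked cell. The unmarked children of marked cells therefore contain at least $|P|-kh\ge|P|/2$ vertices of $P$, and they have at most $kh\cdot2h^2$ pieces in total. One of these pieces has size at least $|P|/(4kh^3)$. Let $A$ be the unmarked cell to which it belongs.
\end{proof}

\section{Long routes between cells}

To move from one cell to a smaller one, we need a route that has \emph{more than} $k$ vertices and ends at a prescribed vertex. Color coding alone does not find one, because all such routes might be much longer than $k$.

\begin{lemma}[Fomin et al.~\cite{FLPSZ}]\label{lem:route}
Given a directed graph, distinct vertices $s$ and $t$, and an integer $k\ge1$, one can find a path from $s$ to $t$ of size greater than $k$, if one exists, in deterministic time $2^{O(k)}n^{O(1)}$.
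\end{lemma}

\begin{proof}
Color coding~\cite{AYZ} finds a path with given ends and a given size $j$, if there is one, in deterministic time $2^{O(j)}n^{O(1)}$. Apply it for $k<j\le2k$. If this fails, let $P$ be a shortest path from $s$ to $t$ among those of size greater than $k$, so that $|P|>2k$. Let $u$ be the $k$th vertex of $P$, and let $P'$ be the part of $P$ strictly after $u$.

Naor, Schulman, and Srinivasan~\cite{NSS} construct, in time $2^{O(k)}n^{O(1)}$, a list of red--blue colorings of the vertices in which every set of $2k$ vertices receives each of its possible colorings. In one of them the first $k$ vertices of $P$ are red and the last $k$ are blue. For that coloring, let $Q$ be any shortest path from $s$ to $u$ among the red vertices. Then $|Q|\le k$.

Suppose that $Q$ meets $P'$, and let $w$ be the first vertex of $Q$ on $P'$. Follow $Q$ to $w$ and then follow $P'$ to $t$. The resulting path contains the red vertex $w$ and the last $k$ vertices of $P$, so its size exceeds $k$. It is shorter than $P$, because fewer than $k$ vertices precede $w$ on $Q$ and at least $k$ precede it on $P$. This contradicts the choice of $P$. Hence $Q$ followed by $P'$ is a path of size greater than $k$, and the minimality of $P$ gives $|Q|=k$.

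The algorithm tries every coloring in the list and every choice of $u$, and computes a shortest red path $Q$ from $s$ to $u$. If $Q$ has size $k$ and does not contain $t$, it searches for a path from $u$ to $t$ that avoids the rest of $Q$. Any path found in this way completes $Q$ to a solution, and we have shown that some trial succeeds.
\end{proof}

We now compute, for each cell $S$ and each $v\in S$, a path $\pi(S,v)$ in $G[S]$ that starts at $v$. The cells are processed in increasing order of size. For every cell $A\subseteq S\setminus\{v\}$ and every $a\in A$, we use Lemma~\ref{lem:route} to look for a path of size greater than $k$ from $v$ to $a$ in the graph
\[
G[(S\setminus A)\cup\{a\}].
\]
If one is found, we continue it along $\pi(A,a)$. The two paths share only $a$, so the result is a path of size at least $k+|\pi(A,a)|$. We let $\pi(S,v)$ be the longest path obtained in this way, or the single vertex $v$ if none is obtained. The whole computation uses Lemma~\ref{lem:route} at most $n^4$ times.

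\begin{lemma}\label{lem:descent}
Let $D=4kh^4$ and let $i\ge0$ be an integer. If $S$ is a cell such that $G[S]$ has a path of size at least $D^i$, then $|\pi(S,v)|>ik$ for every $v\in S$.
\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being trivial. Let $i\ge1$. By Lemma~\ref{lem:start}, $G[S]$ has a path $P$ that starts at $v$ and has size at least $D^i/h\ge2kh$. Apply Lemma~\ref{lem:avoid} to $P$, taking $Z$ to be the first $k$ vertices of $P$ itself. We obtain a cell $A\subseteq S\setminus Z$ that contains a path of size at least $D^i/(4kh^4)=D^{i-1}$.

Let $a$ be the first vertex of $P$ in $A$. The part of $P$ from $v$ to $a$ lies in $(S\setminus A)\cup\{a\}$, and its size exceeds $k$ because $A$ avoids $Z$. The search for the pair $(A,a)$ therefore succeeds. The route that it returns may have nothing to do with $P$, but it enters $A$ only at its last vertex. By induction,
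\[
|\pi(S,v)|\ge k+|\pi(A,a)|>k+(i-1)k=ik,
\]
as required.
\end{proof}

\begin{theorem}\label{thm:main}
Given an $n$-vertex directed graph $G$ and an integer $k\ge\max\{4,\log n\}$, one can find in deterministic time $2^{O(k)}$ a path of size at least
\[
\min\left\{L,\ \frac{k\log L}{24\log k}\right\}.
\]
\end{theorem}

\begin{proof}
Return the longest of the following: a path of size $\min\{L,k\}$ found by color coding, the path of Lemma~\ref{lem:easy}, and the paths $\pi(S,v)$. Since $n\le2^k$, the running time is $2^{O(k)}$.

Let $x=\log L/\log k$. We must show that the returned path has size at least $\min\{L,kx/24\}$. If $x\le24$, the path found by color coding is long enough. If $h\ge k^2$, the path of Lemma~\ref{lem:easy} is long enough, because $x\le\log n\le k$.

In the remaining case, $x>24$ and $h<k^2$, so $D\le4k^9\le k^{10}$. By (c), a longest path of $G$ is divided among the cells of depth one into at most $h$ subpaths. One of these cells thus contains a path of size at least $L/h\ge k^{x-2}$. Lemma~\ref{lem:descent} applies to it with
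\[
i=\left\lfloor\frac{x-2}{10}\right\rfloor\ge\frac{x-12}{10}\ge\frac{x}{20},
\]
and gives a path of size greater than $kx/20$.
\end{proof}

\begin{corollary}\label{cor:ratio}
The longest path in a directed graph can be approximated within a factor of $O(n\log\log n/\log^2 n)$ in deterministic polynomial time. For every constant $C\ge1$, it can be approximated within a factor of $O(n\log\log n/\log^{C+1}n)$ in deterministic time $2^{O(\log^C n)}$.
\end{corollary}

\begin{proof}
We may assume that $L\ge2$. The ratio achieved in Theorem~\ref{thm:main} is at most the larger of $1$ and $(24\log k/k)(L/\log L)$, and $L/\log L=O(n/\log n)$. Choose $k=\Theta(\log^C n)$; the first statement is the case $C=1$.
\end{proof}

In particular, a path of size $\Omega(\log^2 n/\log\log n)$ can be found in polynomial time whenever $L\ge n^{\Omega(1)}$, whatever the vertex degrees. The theorem also shows that a path of a given size can be found in subexponential time as soon as a superpolynomially longer one exists.

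\begin{corollary}
For $2\le K\le L$, a path of size $K$ can be found in deterministic time $2^{O(K\log K/\log L)}n^{O(1)}$, without knowledge of $L$.
\end{corollary}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:main} for successive values of $k$, starting from $\max\{4,\lceil\log n\rceil\}$, until it returns a path of size at least $K$. It succeeds whenever $k\ge24K\log K/\log L$: if $k\le K$ this follows from the bound in the theorem, and if $k>K$ the color coding step succeeds.
\end{proof}

\section{The threshold of approximability}

We now recall the construction of Bj\"orklund, Husfeldt, and Khanna~\cite{BHK}, allowing an arbitrary graph at its leaves so that it can be used again in the next section.

An instance of the \emph{two disjoint paths problem} is a directed graph $H$ with four distinct vertices $s_1,t_1,s_2,t_2$. It is \emph{positive} if there are vertex-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$, and \emph{negative} otherwise. The reduction of Fortune, Hopcroft, and Wyllie~\cite{FHW} converts a 3SAT formula, in polynomial time, into an instance that is positive exactly when the formula is satisfiable. It uses a gadget of constant size for each occurrence of a literal, so the number of vertices is linear in the number of clauses.

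Let $B$ be a directed graph with a given Hamiltonian path, whose first and last vertices we call the \emph{entry} and \emph{exit} of $B$. Let $G_0=B$. For $d\ge1$, form $G_d$ from a copy of $H$ and two copies $G'$ and $G''$ of $G_{d-1}$ by adding three edges: one from $t_1$ to the entry of $G'$, one from the exit of $G'$ to the entry of $G''$, and one from the exit of $G''$ to $s_2$. The entry of $G_d$ is $s_1$ and its exit is $t_2$.

Thus $G_d$ consists of \emph{blocks} arranged in a complete binary tree, with $2^d$ copies of $B$ at the leaves and $2^d-1$ copies of $H$ at the internal nodes. The union of the blocks below and including any non-root node is entered by exactly one edge and left by exactly one edge.

\begin{lemma}[after~\cite{BHK}]\label{lem:tree}
If $H$ is positive, then $G_d$ has a path through all vertices of all copies of $B$. If $H$ is negative, then every path in $G_d$ meets at most $4d+1$ blocks.
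\end{lemma}

\begin{proof}
If $H$ is positive, we obtain such a path from entry to exit by induction. Take the path from $s_1$ to $t_1$, then the paths through $G'$ and $G''$, and then the path from $s_2$ to $t_2$.

Suppose that $H$ is negative, and let $P$ be a path in $G_d$. Call a node of the tree \emph{special} if an end of $P$ lies in a block of its subtree. The root is special, and each level has at most two special nodes. If $P$ meets the subtree of a node that is not special, it does so in a single subpath from the entry to the exit. This subpath stays in the block of that node. Otherwise it would leave that copy of $H$ at $t_1$ and return at $s_2$, giving disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$. Hence $P$ meets only the root block and the blocks of children of special nodes.
\end{proof}

\begin{theorem}\label{thm:threshold}
Suppose that there is no $\delta>0$ for which 3SAT formulas with $m$ clauses can be decided in deterministic time $2^{O(m^{1-\delta})}$. Then for all constants $C\ge1$ and $\epsilon>0$, deterministic algorithms with running time $2^{O(\log^C n)}$ can approximate the directed longest path within $O(n/\log^{C+1-\epsilon}n)$, but not within $O(n/\log^{C+1+\epsilon}n)$.
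\end{theorem}

\begin{proof}
The upper bound follows from Corollary~\ref{cor:ratio}. For the lower bound, choose a rational number $\beta$ with $1/(C+\epsilon)<\beta<1/C$. Given a formula with $m$ clauses, construct $H$ with $O(m)$ vertices, let $B$ be a path with as many vertices as $H$, and let $d=\lceil m^\beta\rceil$. The number $n$ of vertices of $G_d$ satisfies $\log n=\Theta(m^\beta)$.

If the formula is satisfiable, then $L\ge n/2$ by Lemma~\ref{lem:tree}, so an algorithm with ratio $O(n/\log^{C+1+\epsilon}n)$ returns a path of size $\Omega(\log^{C+1+\epsilon}n)$. If it is unsatisfiable, every path has size $O(dm)=O(\log^{1+1/\beta}n)$, which is asymptotically smaller. For all sufficiently large $m$ the algorithm would distinguish the two cases, in time $2^{O(m^{\beta C})}$ with $\beta C<1$.
\end{proof}

\section{Longest path and acyclic induced subgraph}

Call a set of vertices \emph{acyclic} if it induces an acyclic subgraph. Eppstein~\cite{Epp} showed that the barrier of the previous section disappears for an algorithm that may return either a path or an acyclic set, as it prefers: the two ratios can then be $n^\epsilon$ and $n^{1-\epsilon}$. To show that this is the limit, we use the upper part of $G_d$ to hide the long paths and its leaves to hide the large acyclic sets.

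\begin{theorem}
Let $0<\epsilon<1$ and $0<\delta<\min\{\epsilon,1-\epsilon\}$ be constants. Unless \PNP, no polynomial-time algorithm returns, for every $n$-vertex directed graph, either an $n^{\epsilon-\delta}$-approximate longest path or an $n^{1-\epsilon-\delta}$-approximate largest acyclic set.
\end{theorem}

\begin{proof}
By perturbing $\epsilon$ and decreasing $\delta$, we may take both to be rational. Let $\gamma=\delta/3$. Given a 3SAT formula, construct the two disjoint paths instance $H$, and let $q$ be its number of vertices.

By Zuckerman's theorem~\cite{Zuc}, we can also construct in polynomial time an undirected graph $J$ on $p\ge2$ vertices whose independence number is at least $p^{1-\gamma}$ if the formula is satisfiable, and at most $p^\gamma$ if it is not. Both the number of vertices and the independence number are multiplicative under lexicographic products. Replacing $J$ by a lexicographic power of polynomial size, we may therefore assume that $p^\gamma\ge q$.

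Add to $J$ the edges of an arbitrary Hamiltonian path on its vertices. This does not increase the independence number, and it decreases it by at most a factor of two, since a path is bipartite. Let $B$ be obtained from the resulting graph by replacing each edge with two opposite directed edges. As observed in~\cite{Epp}, the acyclic sets of such a graph are exactly the independent sets of the undirected graph.

Form $G_d$ from $H$ and $B$, where $d$ is the least integer with $2^d\ge p^{\epsilon/(1-\epsilon)}$. Its number $n$ of vertices lies between $2^dp$ and $2^{d+1}p$. Hence the construction takes polynomial time, $p=\Theta(n^{1-\epsilon})$, and $2^d=\Theta(n^\epsilon)$.

Suppose that the formula is satisfiable. By Lemma~\ref{lem:tree}, $G_d$ has a path of size at least $n/2$. The only edges between different copies of $B$ lead from a left leaf to its right sibling, so a union of acyclic sets, one from each copy, is acyclic. This gives an acyclic set of size at least $2^dp^{1-\gamma}/2\ge n^{1-\gamma}/4$. An algorithm as in the statement must then return a path of size at least $n^{1-\epsilon+\delta}/2$ or an acyclic set of size at least $n^{\epsilon+2\gamma}/4$.

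Suppose instead that the formula is unsatisfiable. Every block has at most $p$ vertices, so by Lemma~\ref{lem:tree} every path has size at most $(4d+1)p=O(n^{1-\epsilon}\log n)$. An acyclic set has at most $p^\gamma$ vertices in each copy of $B$, and at most $q\le p^\gamma$ in each copy of $H$, so its size is $O(n^{\epsilon+\gamma})$. For sufficiently large $n$, neither of the outputs required in the satisfiable case exists. The size of the output therefore decides the formula.
\end{proof}

\raggedright
\end{document}
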